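\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[A short proof of quantitative bounds for Navier-Stokes]{A short proof of quantitative bounds for critically bounded Navier-Stokes solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Tao showed that a classical solution of the three-dimensional Navier-Stokes equations whose $L^3_x$ norm never exceeds $A$ obeys pointwise bounds that are triple exponential in $A$. We give a short proof of this theorem from the $\eps$-regularity criterion of Caffarelli, Kohn and Nirenberg, two energy estimates, and one application of one Carleman inequality. The argument also removes an exponential from the bounds. As a consequence, at a finite blowup time $T_*$ the $L^3_x$ norm must exceed $(\log\log \frac{1}{T_*-t})^c$ along a sequence of times, where $c>0$ is an absolute constant.
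\end{abstract}

\maketitle

\section{Introduction}

We study a velocity field $u: [0,T] \times \R^3 \to \R^3$ and a pressure $p: [0,T] \times \R^3 \to \R$ solving the Navier-Stokes equations with unit viscosity,
\begin{equation}\label{ns}
\begin{split}
\partial_t u + (u \cdot \nabla) u &= \Delta u - \nabla p,\\
\nabla \cdot u &= 0.
\end{split}
\end{equation}
As in \cite{tao}, a solution is called \emph{classical} if it is smooth and $u$, $p$ and all their derivatives belong to $L^\infty_t L^2_x$. The vorticity $\omega \coloneqq \nabla \times u$ satisfies
\begin{equation}\label{vorticity}
(\partial_t - \Delta)\omega = (\omega \cdot \nabla) u - (u \cdot \nabla) \omega.
\end{equation}
The equations are preserved by translations and by the rescalings that replace $u(t,x)$ and $p(t,x)$ with $r u(r^2 t, rx)$ and $r^2 p(r^2 t, rx)$. The $L^\infty_t L^3_x$ norm of $u$ is unchanged by these operations.

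Escauriaza, Seregin and \v{S}ver\'ak \cite{ess} proved by a compactness argument that a solution cannot blow up while this norm is finite. Tao \cite{tao} made their theorem effective, bounding $u$, $\omega$ and their gradients by a triple exponential of the norm. His proof follows a chain of frequency-localised concentrations backwards in time, constructs epochs and annuli of regularity, and makes three applications of two Carleman inequalities. Barker and Prange \cite{bp} recast the method in physical space, using $\eps$-regularity and the local smoothing theory of Jia and \v{S}ver\'ak \cite{js}; they keep the annuli and the Carleman steps. Later work has extended the method in many directions (see \cite{barker}, \cite{bpop} and the references there). Double exponential bounds appear in \cite{palasek}, \cite{op} under a symmetry assumption or for weighted norms, but to our knowledge the triple exponential has remained the best bound in general.

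Our aim is to give a much shorter proof, which turns out to give a better bound as well. In Section \ref{final-sec} we obtain the following two statements. They imply Theorems 1.2 and 1.4 of \cite{tao}, which have $\exp\exp\exp$ and $\log\log\log$ in place of $\exp\exp$ and $\log\log$.

\begin{theorem}[Quantitative regularity]\label{main-1}
Let $(u,p)$ be a classical solution of \eqref{ns} on $[0,T] \times \R^3$, and suppose that $A \geq 2$ and
\begin{equation}\label{u3}
\|u\|_{L^\infty_t L^3_x} \leq A.
\end{equation}
Then for all $0 < t \leq T$, $x \in \R^3$ and $j \geq 0$,
\begin{equation}\label{all-j}
|\nabla^j u(t,x)| \lesssim_j \left( \exp\exp(A^{O(1)})\, t^{-1/2} \right)^{j+1}.
\end{equation}
In particular, for $j=0,1$,
$$ |\nabla^j u(t,x)| \leq \exp\exp(A^{O(1)})\, t^{-\frac{j+1}{2}}, \qquad |\nabla^j \omega(t,x)| \leq \exp\exp(A^{O(1)})\, t^{-\frac{j+2}{2}}. $$
\end{theorem}

\begin{theorem}[Blowup rate]\label{main-2}
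There is an absolute constant $c>0$ such that every classical solution with a finite maximal time of existence $T_*$ satisfies
$$ \limsup_{t \to T_*^-} \frac{\|u(t)\|_{L^3_x(\R^3)}}{(\log\log \frac{1}{T_*-t})^c} = +\infty. $$
\end{theorem}

Let us describe the proof. We keep the overall plan of \cite{tao}: each length scale at which the solution fails to be regular leaves a definite amount of $L^3_x$ mass at the final time, so there cannot be many such scales. The plan is carried out differently in three respects.

First, we do not track where the mass is. The mass left by a scale $r$ will lie in a set on which $|u|$ is comparable to $1/r$, up to factors depending only on $A$. Widely separated scales therefore give disjoint sets, wherever in space these sets may be. This allows each scale to be treated on its own, and no concentration has to be followed from one scale to the next.

Second, having no prescribed centre, we may work at whichever concentration point is most convenient. At a given scale, the points where the $\eps$-regularity criterion fails form a compact set, and we pick one with the largest first coordinate. The solution is then regular in a whole half-space bordering this point. The half-space replaces the annulus of regularity, and this is where an exponential is saved.

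Third, we pass from the concentration point to the final time in a single step. After normalising, the solution is regular on the union of a short initial slab $(0,2\tau] \times \R^3$ and the region $(0,1] \times \{x_1 \geq 0\}$, and the vorticity concentrates near the origin for $t \leq \tau$. We use a Gaussian Carleman weight whose centre accelerates from the origin into the half-space. One of its superlevel sets contains the concentration, stays inside the regular region, and meets the boundary of the time interval only at $t=1$. Cutting off to this set gives a lower bound for the vorticity at $t=1$.

Apart from the Sobolev, Calder\'on-Zygmund and heat kernel estimates, the only result quoted in the proof of Theorem \ref{main-1} is the $\eps$-regularity criterion, Theorem \ref{ckn} below. Theorem \ref{main-2} also uses Leray's lower bound for the $L^\infty_x$ norm near a blowup time.

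\begin{remark}
Several ingredients are borrowed. The application of Carleman inequalities to the vorticity equation, and backward uniqueness in a half-space, are due to \cite{ess}. The commutator calculation in Lemma \ref{carl} is the standard one, as in \cite{ess-back} and \cite[Lemma 4.1]{tao}, with a time-dependent multiplier as in \cite{ef}. Carleman weights with a moving centre were used by Escauriaza, Kenig, Ponce and Vega \cite{ekpv} in their work on Hardy's uncertainty principle. Proposition \ref{basic}(ii) is a form of Leray's epochs of regularity \cite{leray}, obtained by subtracting the linear evolution as in \cite{cal}, \cite{tao}. Proposition \ref{basic}(iii) is an elementary substitute for the local smoothing estimates of \cite{js}, whose relevance to this problem was recognised in \cite{bp}. We have not found the three devices described above in earlier work on the problem.
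\end{remark}

\begin{remark}
One of the two remaining exponentials is the loss in the Carleman inequality, which makes the mass per scale as small as $\exp(-A^{O(1)})$. The other converts the number of scales into the ratio of the largest scale to the smallest.
\end{remark}

\section{Notation}

We write $X \lesssim Y$, $Y \gtrsim X$ or $X = O(Y)$ if $|X| \leq CY$ with $C$ an absolute constant; subscripts record any further dependence of $C$. The closed ball with centre $x$ and radius $r$ is $B(x,r)$, the standard basis of $\R^3$ is $e_1,e_2,e_3$, and
$$ H \coloneqq \{ x \in \R^3 : x_1 \geq 0 \}. $$
We abbreviate the $L^q_x(\R^3)$ norm to $\|\cdot\|_q$, and we let $L \coloneqq \partial_t - \Delta$ be the heat operator.

For a classical solution one has $p = -\Delta^{-1} \nabla \cdot \nabla \cdot (u \otimes u)$, since the difference of the two sides is harmonic and square integrable. The Calder\'on-Zygmund inequality thus gives
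\begin{equation}\label{cz}
\|p(t)\|_{3/2} \lesssim \|u(t)\|_3^2, \qquad \|p(t)\|_2 \lesssim \|u(t)\|_4^2.
\end{equation}
We measure the size of a solution by the density
$$ \Phi \coloneqq |u|^4 + |p|^2. $$

\section{Basic estimates}

We quote the criterion of Caffarelli, Kohn and Nirenberg \cite{ckn} in the form given in \cite[Lemma 2.2]{ess}, rescaled and specialised to smooth solutions.

\begin{theorem}[$\eps$-regularity]\label{ckn}
There is an absolute constant $\eps_0>0$ with the following property. If $(u,p)$ is a smooth solution of \eqref{ns} on $Q = [t-r^2,t] \times B(x,r)$ and
$$ r^{-2} \iint_Q \left( |u|^3 + |p|^{3/2} \right) < \eps_0, $$
then $|\nabla^j u(t,x)| \lesssim_j r^{-j-1}$ for every $j \geq 0$.
\end{theorem}

The next proposition collects the facts about \eqref{ns} that we shall need.

\begin{proposition}[Initial estimates]\label{basic}
Let $(u,p)$ be a classical solution on $[0,1] \times \R^3$ obeying \eqref{u3} with $A \geq 2$, and let $\eps>0$ be a sufficiently small absolute constant.
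\begin{itemize}
\item[(i)] (Regular points) If $0 < t \leq 1$, $x \in \R^3$ and
\begin{equation}\label{good}
\int_{t/2}^t \int_{B(x,1)} \Phi \leq \eps t^{1/2},
\end{equation}
then
\begin{equation}\label{reg}
|\nabla^j u(t,x)| \lesssim_j t^{-\frac{j+1}{2}} \quad \text{for all } j \geq 0.
\end{equation}
\item[(ii)] (A good starting time) There is $t_0 \in [0,1/2]$ such that
$$ \int_{t_0}^t \int_{\R^3} \Phi \lesssim A^6 (t-t_0) \quad \text{for all } t \in [t_0,1]. $$
\item[(iii)] (Persistence of local smallness) If $R \geq 4$, $t_1 \in [0,1]$ and
$$ \int_{B(0,R^3)} |\omega(t_1,x)|^2\, dx \leq R^{-3}, $$
then
$$ \int_{t_1}^1 \int_{B(0,1)} \Phi \lesssim A^5 R^{-1}. $$
\end{itemize}
\end{proposition}

\begin{proof}
For (i), take $r = (t/2)^{1/2}$ in Theorem \ref{ckn}. By H\"older's inequality,
$$ r^{-2} \iint_Q \left( |u|^3 + |p|^{3/2} \right) \lesssim \left( r^{-1} \iint_Q \Phi \right)^{3/4} \lesssim \eps^{3/4}, $$
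and the claim follows.

We turn to (ii). Put $v(t) \coloneqq e^{t\Delta} u(0)$, so that $\|v(t)\|_6 \lesssim A t^{-1/4}$. The difference $z \coloneqq u-v$ is divergence-free, vanishes at $t=0$, and solves
$$ Lz + (u \cdot \nabla) z + \nabla p = -(u \cdot \nabla) v. $$
Pairing with $z$ gives
$$ \frac12 \partial_t \|z\|_2^2 + \|\nabla z\|_2^2 = \int_{\R^3} v \cdot (u \cdot \nabla) z\, dx \leq \frac12 \|\nabla z\|_2^2 + \frac12 \|u\|_3^2 \|v\|_6^2. $$
The last term is $O(A^4 t^{-1/2})$, so $\int_0^1 \|\nabla z\|_2^2\, dt \lesssim A^4$. By Sobolev's inequality, $\int_0^1 \|u\|_6^2\, dt \lesssim A^4$. Since $\|u\|_4^4 \leq \|u\|_3^2 \|u\|_6^2$, we deduce from \eqref{cz} that $\int_0^1 \int_{\R^3} \Phi \leq M$, where $M$ is a constant multiple of $A^6$. Now choose $t_0 \in [0,1]$ to maximise
$$ t \mapsto \int_0^t \int_{\R^3} \Phi - 2Mt. $$
The maximum is nonnegative, which forces $t_0 \leq 1/2$. Comparing the values at $t_0$ and $t$ gives (ii).

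It remains to prove (iii). Fix a smooth $\phi: \R^3 \to [0,1]$ that is supported in $B(0,1)$ and equals $1$ on $B(0,1/2)$, and write $\phi_\rho(x) \coloneqq \phi(x/\rho)$. Sobolev's inequality and the identity $\|\nabla f\|_2^2 = \|\nabla \times f\|_2^2 + \|\nabla \cdot f\|_2^2$ show that at every time
\begin{equation}\label{divcurl}
\|\phi_\rho u\|_6 \lesssim \|\phi_\rho \omega\|_2 + \|\nabla \phi_\rho\|_6 \|u\|_3 \lesssim \|\phi_\rho \omega\|_2 + A \rho^{-1/2}.
\end{equation}
Taking $\rho = R^3$ and using the hypothesis, we get
$$ \|\phi_R u(t_1)\|_2 \leq \|\phi_R\|_3 \|\phi_{R^3} u(t_1)\|_6 \lesssim A R^{-1/2}. $$
In the local energy identity
$$ \partial_t \|\phi_R u\|_2^2 + 2 \|\phi_R \nabla u\|_2^2 = \int_{\R^3} \left( |u|^2 \Delta(\phi_R^2) + (|u|^2+2p)\, u \cdot \nabla(\phi_R^2) \right) dx, $$
the right-hand side is $O(A^3/R)$, by \eqref{u3}, \eqref{cz} and the bounds
$$ \|\Delta (\phi_R^2)\|_3 + \|\nabla (\phi_R^2)\|_\infty \lesssim R^{-1}. $$
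Hence $\int_{t_1}^1 \|\phi_R \nabla u\|_2^2\, dt \lesssim A^3/R$, and \eqref{divcurl} with $\rho = R$ yields
\begin{equation}\label{u4}
\int_{t_1}^1 \|\phi_R u\|_4^4\, dt \leq A^2 \int_{t_1}^1 \|\phi_R u\|_6^2\, dt \lesssim A^5/R.
\end{equation}
This controls the velocity. In the formula for $p$, split $u \otimes u$ into $\phi_R^2\, u \otimes u$ and $(1-\phi_R^2)\, u \otimes u$. The first piece contributes a function with $L^2_x$ norm $O(\|\phi_R u\|_4^2)$, which is handled by \eqref{u4}. On $B(0,1)$, the contribution of the second is pointwise at most a constant times
$$ \int_{|y| \geq R/2} \frac{|u(t,y)|^2}{|y|^3}\, dy \lesssim A^2 R^{-2}. $$
This proves (iii).
\end{proof}

\section{A Carleman inequality for the heat equation}

Throughout this section $k \geq 2$ is an integer, implied constants may depend on $k$, and $\tau>0$ is sufficiently small depending on $k$. For $0 < t \leq 1$ we set
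$$ \lambda \coloneqq \tau^{-2k-5}, \qquad s \coloneqq 2-t, \qquad m \coloneqq s\, t^{1-k}. $$
Our weight is $e^g$, where
\begin{equation}\label{weight}
g(t,x) \coloneqq \frac{4\lambda t^k x_1 - |x|^2}{4s} + \lambda^2 \gamma(t), \qquad
\gamma(t) \coloneqq \int_{\tau/2}^t \frac{r^{k-1} (\tau^{k+1} - r^{k+1})}{4(2-r)}\, dr.
\end{equation}
At time $t$ this is a Gaussian centred at $2\lambda t^k e_1$. Its value at the spatial origin is governed by $\gamma$, which increases up to time $\tau$ and decreases afterwards. In the quantity $F \coloneqq \partial_t g + \Delta g + |\nabla g|^2$ the terms quadratic in $x$ cancel, leaving
\begin{equation}\label{F-def}
F = \frac{k \lambda t^{k-1} x_1}{s} + \lambda^2 \left( \gamma'(t) + \frac{t^{2k}}{s^2} \right) - \frac{3}{2s}.
\end{equation}
The multiplier $m$ is chosen to make the coefficient of $x_1$ in $mF$ constant:
$$ mF = k\lambda x_1 + \lambda^2 \left( \frac{\tau^{k+1} - t^{k+1}}{4} + \frac{t^{k+1}}{s} \right) - \frac32 t^{1-k}. $$
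As $1/s$ is increasing and at least $1/2$, it follows that
\begin{equation}\label{convex}
\partial_t (mF) \geq \frac{k+1}{4} \lambda^2 t^k \geq k\, \frac{m}{t^2} \quad \text{for } \tau^2 \leq t \leq 1,
\end{equation}
where the second inequality uses $\lambda^2 t^{2k+1} \geq \tau^{-8} \geq 8$.

\begin{lemma}[Carleman inequality]\label{carl}
Let $w: [0,1] \times \R^3 \to \R^3$ be smooth, compactly supported, and zero for $t \leq \tau^2$. Then
\begin{multline*}
k \int_0^1 \int_{\R^3} \left( \frac{|\nabla w|^2}{t} + \frac{|w|^2}{t^2} \right) m e^g\, dx dt \\
\leq \int_0^1 \int_{\R^3} |Lw|^2\, m e^g\, dx dt + \int_{\R^3} (F |w|^2 e^g)(1,x)\, dx.
\end{multline*}
\end{lemma}

\begin{proof}
Write $\langle a,b \rangle \coloneqq \int_{\R^3} a \cdot b\ e^g dx$ and $\|a\|^2 \coloneqq \langle a,a \rangle$. We have $L = D-S$, where
$$ D \coloneqq \partial_t + \nabla g \cdot \nabla + \tfrac12 F, \qquad S \coloneqq \Delta + \nabla g \cdot \nabla + \tfrac12 F. $$
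For compactly supported $a,b$, integration by parts gives
\begin{align}
\partial_t \langle a,b \rangle &= \langle Da,b \rangle + \langle a,Db \rangle, \label{skew}\\
-\langle Sa,b \rangle &= \langle \nabla a,\nabla b \rangle - \tfrac12 \langle Fa,b \rangle. \label{sym}
\end{align}
Since the Hessian of $g$ is $-\frac{1}{2s}$ times the identity, we also have
\begin{align*}
D \partial_i w &= \partial_i Dw + \tfrac{1}{2s} \partial_i w - \tfrac12 (\partial_i F) w, \\
D(Fw) &= F Dw + (\partial_t F + \nabla g \cdot \nabla F) w.
\end{align*}
By \eqref{skew}, the energy $E \coloneqq \|\nabla w\|^2 - \frac12 \langle Fw,w \rangle$ therefore obeys
\begin{align*}
\partial_t E &= 2 \langle \nabla w, \nabla Dw \rangle - \langle Fw, Dw \rangle + \tfrac1s \|\nabla w\|^2 - \tfrac12 \langle (\partial_t F) w,w \rangle \\
&\quad - \langle (\nabla F \cdot \nabla) w, w \rangle - \tfrac12 \langle (\nabla g \cdot \nabla F) w, w \rangle.
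\end{align*}
The second line equals $-\frac12 \int \nabla F \cdot \nabla(|w|^2 e^g)\, dx$, which vanishes because $\Delta F = 0$. By \eqref{sym}, the first two terms add up to
$$ -2 \langle Sw,Dw \rangle = \tfrac12 \|Dw-Sw\|^2 - \tfrac12 \|Dw+Sw\|^2 \leq \tfrac12 \|Lw\|^2. $$
Using $m' + m/s = -(k-1) m/t$, we arrive at
$$ \partial_t (mE) + (k-1) \frac{m}{t} \|\nabla w\|^2 + \frac12 \langle \partial_t(mF)\, w, w \rangle \leq \frac{m}{2} \|Lw\|^2. $$
Multiply by $2$ and integrate over $[\tau^2,1]$. The lemma follows from \eqref{convex}, the inequality $2(k-1) \geq k$, and the fact that $-2mE \leq \langle Fw,w \rangle$ at $t=1$.
\end{proof}

The following consequence does the work of both unique continuation and backward uniqueness.

\begin{proposition}[From a slab to a half-space]\label{half}
Let $\omega: [0,1] \times \R^3 \to \R^3$ be a smooth function. Suppose that on the region
$$ \Omega \coloneqq \left( (0,2\tau] \times \R^3 \right) \cup \left( (0,1] \times H \right) $$
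it satisfies
\begin{equation}\label{hyp}
t^2 |\omega|^2 + t^3 |\nabla \omega|^2 \leq k, \qquad |L\omega|^2 \leq (k-1) \left( \frac{|\nabla \omega|^2}{t} + \frac{|\omega|^2}{t^2} \right),
\end{equation}
and suppose that
\begin{equation}\label{conc}
\int_{B(0,\tau^{-3})} |\omega(t,x)|^2\, dx \geq \tau^3 \quad \text{for all } 0 \leq t \leq \tau.
\end{equation}
Then $|\omega(1,x_*)| \geq e^{-\lambda^2}$ for some $x_* \in H$.
\end{proposition}

\begin{proof}
We first locate the set $K \coloneqq \{ (t,x) \in [0,1] \times \R^3 : g(t,x) \geq 0 \}$. On $[\tau/4,3\tau/4]$ we have $\gamma' \gtrsim \tau^{2k}$, so for some $c>0$ depending only on $k$,
$$ \gamma \leq -c\tau^{2k+1} \text{ on } [0,\tau/4], \qquad \gamma \geq c\tau^{2k+1} \text{ on } [3\tau/4,\tau]. $$
Also $\gamma \leq 1$ everywhere, and $\gamma<0$ on $[2\tau,1]$ because
$$ \gamma(2\tau) \leq \int_0^{2\tau} \frac{r^{k-1} (\tau^{k+1}-r^{k+1})}{4(2-\tau)}\, dr = \frac{2^k \tau^{2k+1}}{4(2-\tau)} \left( \frac1k - \frac{2^{k+1}}{2k+1} \right) < 0. $$
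Completing the square in \eqref{weight} gives $g \leq \lambda^2 (t^{2k} + \gamma(t))$. We draw three conclusions.
\begin{itemize}
\item[(a)] $K \subset (\tau^2,1] \times B(0,6\lambda)$. Indeed, for $t \leq \tau^2$ we have $g \leq \lambda^2 (\tau^{4k} - c\tau^{2k+1}) < 0$, while on $K$ we have $|x|^2 \leq 4\lambda |x| + 8\lambda^2$.
\item[(b)] $K \subset \Omega$. Indeed, if $t \geq 2\tau$ then $\gamma(t)<0$, so $g \geq 0$ forces $x_1>0$.
\item[(c)] On $[3\tau/4,\tau] \times B(0,\tau^{-3})$ we have
$$ g \geq c \lambda^2 \tau^{2k+1} - \lambda \tau^{-3} - \tau^{-6} = c\lambda \tau^{-4} - \lambda \tau^{-3} - \tau^{-6} \geq \lambda. $$
\end{itemize}

Let $\eta: \R \to [0,1]$ be a fixed smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We apply Lemma \ref{carl} to $w \coloneqq \eta(g)\, \omega$, which is supported in $K$. Set
$$ I \coloneqq \int_0^1 \int_{\R^3} \left( \frac{|\nabla w|^2}{t} + \frac{|w|^2}{t^2} \right) m e^g\, dx dt, $$
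so that the left-hand side in the lemma is $kI$.

Where $g>1$ we have $w = \omega$, so by (b) and \eqref{hyp} this region contributes at most $(k-1) I$ to the integral of $|Lw|^2 m e^g$. By (a), (b) and \eqref{hyp}, the volume of $K$ and the values on $K$ of
$$ m, \quad F, \quad \partial_t g, \quad \nabla g, \quad \Delta g, \quad \omega, \quad \nabla \omega, \quad L\omega $$
are all bounded by $\lambda^{O(1)}$. The region $0 \leq g \leq 1$, where $e^g \leq e$, thus contributes at most $\lambda^{O(1)}$. Finally, at $t=1$ we have $g \leq \lambda^2$, and $w$ is supported in $H$. The lemma therefore gives
$$ I \leq \lambda^{O(1)} \Bigl( 1 + e^{\lambda^2} \sup_{x \in H} |\omega(1,x)|^2 \Bigr). $$
On the other hand, (c), \eqref{conc} and $m \geq 1$ show that $I \geq \frac14 \tau^4 e^\lambda$. For small $\tau$ this lower bound exceeds any fixed power of $\lambda$, and so $\sup_{x \in H} |\omega(1,x)|^2 > e^{-\lambda^2}$. The claim follows.
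\end{proof}

\section{Main estimate}

We can now show that at any one scale, the solution is either regular or leaves a trace of the corresponding amplitude at the final time.

\begin{theorem}[Main estimate]\label{main-est}
Let $A$ be larger than a suitable absolute constant. There is $\delta$ depending only on $A$, with $\exp(-A^{O(1)}) \leq \delta \leq 1/2$, such that every classical solution on $[t_*-r^2,t_*] \times \R^3$ obeying \eqref{u3} has at least one of the following properties.
\begin{itemize}
\item[(i)] $|\nabla^j u(t_*,x)| \lesssim_j r^{-j-1}$ for all $x \in \R^3$ and $j \geq 0$.
\item[(ii)] There is a ball of radius $\delta r$ on which $\delta r^{-1} \leq |u(t_*,x)| \leq \delta^{-1} r^{-1}$.
\end{itemize}
The implied constants in (i) do not depend on $A$.
\end{theorem}

\begin{proof}
Normalise the time interval to $[0,1]$, and take $t_0$ from Proposition \ref{basic}(ii). Discard the times before $t_0$ and rescale $[t_0,1]$ to $[0,1]$. This second rescaling changes lengths by a factor of at most $\sqrt2$, which will be harmless, and after it we have
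$$ \int_0^t \int_{\R^3} \Phi \lesssim A^6 t \quad \text{for all } 0 \leq t \leq 1. $$
Set $\tau \coloneqq A^{-13}$. For $t \leq 2\tau$ we have $A^6 t \lesssim A^{-1/2} t^{1/2}$. As $A$ is large, \eqref{good} and hence \eqref{reg} hold throughout $(0,2\tau] \times \R^3$.

To deal with later times, consider the set
$$ \Sigma \coloneqq \left\{ x \in \R^3 : \int_\tau^1 \int_{B(x,1)} \Phi \geq \eps \tau^{1/2} \right\}. $$
It is compact, because $\Phi$ is integrable on $[0,1] \times \R^3$. If $x \notin \Sigma$, then \eqref{good} and \eqref{reg} hold at $(t,x)$ for every $t \in [2\tau,1]$. In particular, (i) holds if $\Sigma$ is empty.

Suppose that $\Sigma$ is not empty. Choose a point of $\Sigma$ at which $x_1$ is maximal, and translate it to the origin. Then $\Sigma$ misses the interior of $H$, so by continuity \eqref{reg} holds on all of the region $\Omega$ of Proposition \ref{half}. Together with the vorticity equation \eqref{vorticity}, this gives \eqref{hyp} for some absolute constant $k$.

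The concentration hypothesis \eqref{conc} also holds. If it failed at a time $t_1 \leq \tau$, then Proposition \ref{basic}(iii) with $R = \tau^{-1}$, combined with $0 \in \Sigma$, would give $\eps \tau^{1/2} \lesssim A^5 \tau$. This is false for large $A$.

Proposition \ref{half} now provides $x_* \in H$ with
$$ |\omega(1,x_*)| \geq \mu \coloneqq \exp(-A^{13(4k+10)}). $$
It remains to pass from the vorticity to the velocity $U \coloneqq u(1,\cdot)$. By \eqref{reg}, the functions $U$, $\nabla U$ and $\nabla^2 U$ are $O(1)$ on $H$. Pick $i \in \{1,2,3\}$ with $|\partial_i U(x_*)| \gtrsim \mu$. For $h>0$ the segment from $x_*$ to $x_* + h e_i$ lies in $H$, so
$$ |U(x_* + h e_i) - U(x_*)| \geq h |\partial_i U(x_*)| - O(h^2). $$
Taking $h$ to be a small multiple of $\mu$, we find $y \in H$ with $|U(y)| \gtrsim \mu^2$. By the gradient bound, $\mu^2 \lesssim |U| \lesssim 1$ on $H \cap B(y,c\mu^2)$ for a small absolute constant $c>0$, and this set contains a ball of radius $c\mu^2/2$. Since $\mu$ is small, (ii) holds with $\delta \coloneqq \mu^3$, with enough room to undo the second rescaling.
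\end{proof}

\section{Applications}\label{final-sec}

\begin{proof}[Proof of Theorem \ref{main-1}]
Replacing $A$ by a fixed power of itself, we may assume that it is as large as Theorem \ref{main-est} requires. Fix $0 < t \leq T$, and apply that theorem with $t_* = t$ at each of the scales
$$ r_n \coloneqq \delta^{3n} t^{1/2}, \qquad n = 0,1,2,\dots. $$
Whenever alternative (ii) occurs at scale $r_n$, we obtain a ball $B_n$ with
$$ \int_{B_n} |u(t,x)|^3\, dx \geq (\delta r_n)^3 (\delta r_n^{-1})^3 = \delta^6. $$
On $B_n$ the values of $|u(t,\cdot)|$ lie in $[\delta r_n^{-1}, \delta^{-1} r_n^{-1}]$. These intervals are pairwise disjoint, and hence so are the balls. By \eqref{u3}, alternative (ii) occurs for at most $A^3 \delta^{-6}$ values of $n$. Thus (i) occurs for some $n \leq A^3 \delta^{-6}$. For this $n$,
$$ r_n^{-1} \leq \exp\left( 3 A^3 \delta^{-6} \log \tfrac{1}{\delta} \right) t^{-1/2} \leq \exp\exp(A^{O(1)})\, t^{-1/2}, $$
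and (i) gives \eqref{all-j}. The remaining assertions are the cases $j \leq 2$ of \eqref{all-j}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Let $C$ be an absolute constant for which Theorem \ref{main-1} gives $\|u(t)\|_\infty \leq \exp\exp(A^C)\, t^{-1/2}$, and put $c \coloneqq 1/(2C)$. If the limit superior were finite, there would be $M \geq 2$ such that
$$ \|u(t)\|_3 \leq M (\log\log X(t))^c \quad \text{for } 0 \leq t < T_*, \qquad X(t) \coloneqq 100 + \frac{1}{T_*-t}. $$
Since $X$ is increasing, Theorem \ref{main-1} on $[0,t]$ would then give
$$ \|u(t)\|_\infty \leq \exp\exp\left( M^C (\log\log X(t))^{1/2} \right) t^{-1/2} \leq (T_*-t)^{-1/4} $$
for $t$ close to $T_*$. But Leray \cite{leray} proved that $\|u(t)\|_\infty \gtrsim (T_*-t)^{-1/2}$ for all $t<T_*$ whenever $T_*$ is finite. This contradiction completes the proof.
\end{proof}

\end{document}
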